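\documentclass{smfart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Fp{\mathbb F_p}
\newcommand\E{\mathcal E}
\newcommand\T{\mathcal T}
\newcommand\bR{\mathbf R}
\newcommand\bC{\mathbf C}
\newcommand\bF{\mathbf F}
\newcommand\one{\mathbf 1}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\tr{\operatorname{tr}}
\newcommand\rk{\operatorname{rank}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Frac{\operatorname{Frac}}
\newcommand\defi[1]{\textbf{#1}}

\title[Pisot substitutions with singular incidence matrix]{Pure discreteness of Pisot substitutions with singular incidence matrix: the optimal number of letters}
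\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\frontmatter

\begin{abstract}
Consider a primitive substitution on $K$ letters whose Perron eigenvalue has degree $d \geq 2$, and whose other eigenvalues have modulus less than one, zero being allowed. We prove that its subshift has pure discrete spectrum when $K < 2d$, and for every $d$ we give a counterexample with $K = 2d$. For the tiling flow we can allow one more eigenvalue of arbitrary size, and for a Pisot unit no bound on $K$ is needed. These results come from two restrictions on the primes dividing the coincidence rank, which hold for every primitive substitution with an irrational Pisot eigenvalue as Perron eigenvalue.
\end{abstract}

\maketitle

\tableofcontents

\mainmatter

\section{Introduction}

Rauzy~\cite{rauzy} discovered in 1982 that the Tribonacci subshift is measurably isomorphic to a translation of the two-dimensional torus. In 2001, Arnoux and Ito~\cite{AI} carried his construction over to irreducible unit Pisot substitutions. The Pisot substitution conjecture asserts that the spectrum of an irreducible Pisot substitution is always pure discrete. In the unit case, Mercat and Akiyama~\cite{MA} proved that pure discreteness is equivalent to the existence of an inner point in a piece of the discrete line.

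The conjecture was proved for two letters in~\cite{BD,HS}. Barge proved the pure discreteness of the tiling flow for Pisot $\beta$-substitutions~\cite{B3}, and for Pisot substitutions that are injective on initial letters and constant on final letters~\cite{B2}. A preprint of Nakaishi~\cite{N}, which we do not use, announces a proof of the conjecture.

This article studies how far the irreducibility can be relaxed. Let $s$ be a primitive substitution on $K$ letters whose Perron eigenvalue $\beta$ is a Pisot number of degree $d \geq 2$. Irreducibility means that $K=d$. For larger alphabets, the spectrum may have a continuous part~\cite{BBJS,BG}, and the obstruction is an integer called the coincidence rank~\cite{BK,BBK}. The closest earlier result is due to Barge~\cite{B1}: if this integer is $2$ and the norm of $\beta$ is odd, then the first cohomology of the tiling space has dimension at least $2d-1$.

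Suppose first that all the eigenvalues other than $\beta$ have modulus less than one. They are then the conjugates of $\beta$, together with $0$ repeated $K-d$ times. We prove that
\begin{center}
\emph{the subshift has pure discrete spectrum as soon as $K \leq 2d-1$,}
\end{center}
whether or not $\beta$ is a unit: see theorem~\ref{thm_main}. The bound is optimal for every $d$: see theorem~\ref{thm_ex}. The case $K=d$ shows in particular that the inner point of~\cite{MA} always exists. For the tiling flow, the theorem allows one further non-zero eigenvalue, and it needs no bound on $K$ when $\beta$ is a unit. We expect that $K<2d$ suffices for the tiling flow whatever the other eigenvalues are, but we do not prove this: see conjecture~\ref{conj}.

The proof attaches to each prime $p$ dividing the coincidence rank a module over a ring of Laurent polynomials in $d$ variables. Its rank is at most $K-d+1$. The substitution acts on the variables, and this action is $p$-adically invertible in some directions and contracting in the others. Two invertible directions force two further non-zero eigenvalues. If there is at most one invertible direction, the contraction forces the rank to be at least $d+1$, so that $K \geq 2d$.

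Section~\ref{s_crit} states the results. The module is built in section~\ref{s_mod}, and its rank is estimated in section~\ref{s_rank}. The last section contains the examples.

\section{A criterion for a Pisot substitution to have pure discrete spectrum} \label{s_crit}

\subsection{Substitutions and tilings}

In the whole article, $s$ is a primitive substitution over an alphabet $A$ of cardinality $K$, with incidence matrix $M = (|s(b)|_a)_{a,b \in A}$. The Perron eigenvalue $\beta$ of $M$ is a Pisot number of degree $d \geq 2$, with minimal polynomial $\chi$. We write
\[
	\chi = X^d + c_1X^{d-1} + \dots + c_d, \qquad \det(X - M) = \chi(X)\, g(X).
\]

Let $(\ell_a)_{a \in A}$ be a positive left eigenvector of $M$ with coordinates in $\Q(\beta)$. A \defi{tile} $e = (a,x)$ is the interval $[x, x+\ell_a]$ labeled by the letter $a$. Its \defi{inflation} $\sigma(e)$ is the sequence of consecutive tiles that starts at $\beta x$ and spells the word $s(a)$. The \defi{tiling flow} is the action of $\R$ by translation on the tilings that spell a word of the subshift of $s$. The flow and the subshift are uniquely ergodic.

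\begin{thm} \label{thm_main}
	Assume that $g$ has at most one non-zero root, counted with multiplicity, and that one of the following holds:
	\begin{enumerate}
		\item $K < 2d$,
		\item $\gcd(c_2, \dots, c_d) = 1$, which is the case if $\beta$ is a unit.
	\end{enumerate}
	Then the tiling flow of $s$ has pure discrete spectrum. If moreover $g = X^{K-d}$, then the subshift of $s$ has pure discrete spectrum.
\end{thm}

For a prime $p$ and a monic polynomial $P \in \Z[X]$, let $\nu_p(P)$ be the number of non-zero roots of $P$ in $\overline{\Fp}$, counted with multiplicity.

The powers of a Pisot number all have the same degree. So, replacing $s$ by a power changes neither the tiling flow, nor $d$, $\nu_p(\chi)$ and $\nu_p(g)$. We can therefore assume that the flow contains a tiling $\T$ that is fixed by $\sigma$ and has a vertex at $0$. This tiling is repetitive. A \defi{return vector} is a difference $x-x'$, where $(a,x)$ and $(a,x')$ belong to $\T$ for some letter $a$. We use two known results.

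\begin{thm}[overlap criterion, \cite{S,LMS}] \label{thm_ov}
	The tiling flow has pure discrete spectrum if and only if, for all $e, e' \in \T$ and every return vector $x$ such that the interiors of $e+x$ and $e'$ meet, the patches $\sigma^n(e+x)$ and $\sigma^n(e')$ have a common tile for some $n$.
\end{thm}

The Meyer property assumed in~\cite{LMS} holds here because $\beta$ is a Pisot number.

\begin{thm}[\cite{CS}] \label{thm_cs}
	If two positive vectors of lengths $\ell$ and $\ell'$ satisfy $(\ell - \ell')M^n \to 0$, then they give conjugate tiling flows.
\end{thm}

If $g = X^{K-d}$, this applies to a suitable constant vector $\ell'$. The flow is then a suspension of the subshift with constant roof, so one has pure discrete spectrum if and only if the other has.

\subsection{Coincidence rank}

Let $\Lambda$ be the group generated by the return vectors. It is a non-zero subgroup of $L = \sum_a \Z \ell_a$, and $\beta\Lambda \subseteq \Lambda$. Hence it is free of rank $d$, and dense in $\R$. The set
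\[
	\E = \{ e + x \mid e \in \T,\ x \in \Lambda \}
\]
consists of $K$ orbits of $\Lambda$, one for each letter, and it is stable by inflation. Two tiles of $\E$ are \defi{adjacent} if they are consecutive in some $\T+x$ with $x \in \Lambda$. The tilings $\T+x$ and $\T+x'$ share a tile when $x-x'$ is a return vector. Therefore
\begin{equation} \label{e_conn}
	\text{any two tiles of $\E$ are joined by a sequence of adjacent tiles.}
\end{equation}

A real number is \defi{generic} if it is not in $\Q(\beta)$. For generic $t$, let $\E_t$ be the set of tiles of $\E$ containing $t$. For $e \in \E_t$, let $\Phi^n_t(e)$ be the tile of $\sigma^n(e)$ containing $\beta^n t$.

A \defi{stack} is a finite non-empty set $S \subseteq \E$ such that the intersection $I(S)$ of the interiors of its tiles is non-empty. Its \defi{descendants} of order $n$ are the stacks $\Phi_t^n(S)$, for generic $t \in I(S)$. If $S' = \Phi_t^n(S)$, then $\beta^{-n}I(S') \subseteq I(S)$, and $\Phi^n_{t'} = \Phi^n_t$ on $S$ for every generic $t' \in \beta^{-n}I(S')$. So a descendant of a descendant is a descendant. A stack is \defi{rigid} if all its descendants have the same cardinality as itself.

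The \defi{width} of a stack is the largest modulus of $x-x'$ under the non-identity embeddings of $\Q(\beta)$, where $x$ and $x'$ run over the left endpoints of its tiles. As $\beta$ is a Pisot number, there are constants $\rho<1$ and $C_0$ such that the descendants of order one of a stack of width $w$ have width at most $\rho w + C_0$. Fix $C > C_0/(1-\rho)$, and say that a stack is \defi{narrow} if its width is at most $C$. The descendants of a narrow stack are narrow, and so are the descendants of large order of any stack. Only finitely many elements of $L$ satisfy a given bound under all the embeddings. Hence there are finitely many narrow stacks modulo $\Lambda$.

It follows that the cardinality of a rigid stack is bounded. As in~\cite{BK,BBK}, we call its maximum $r$ the \defi{coincidence rank}. For $e, e' \in \E_t$, we write $e \sim_t e'$ if $\Phi_t^n(e) = \Phi_t^n(e')$ for some $n$. We denote by $C_t$ the set of classes of this equivalence relation.

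\begin{lemme} \label{l_G}
	There is a dense set $G$ of generic numbers, with $G + \Lambda = G = \beta G$, such that for every $t \in G$:
	\begin{enumerate}
		\item the set $C_t$ has $r$ elements, and $\Phi^1_t$ induces a bijection $C_t \to C_{\beta t}$,
		\item for every finite $S \subseteq \E_t$, the relations $\sim_t$ and $\sim_{t'}$ agree on $S$ for all $t' \in G$ close enough to $t$.
	\end{enumerate}
\end{lemme}

\begin{proof}
	Let $S$ be a stack and $U \subseteq I(S)$ an open interval. Choose $n$ and a generic $t \in U$ that minimize the cardinality of $S' = \Phi^n_t(S)$. By increasing $n$ we get $\beta^{-n}I(S') \subseteq U$, and then $S'$ is rigid by minimality. Thus, for all generic $t$ in a dense open subset of $I(S)$, some $\Phi^n_t(S)$ is rigid.

	There are countably many stacks. So the generic $t$ such that every stack $S \subseteq \E_t$ has a rigid image $\Phi_t^n(S)$ form a residual set. Let $G$ be the intersection of its images under the countable group generated by $t \mapsto \beta t$ and the translations by $\Lambda$. It is dense by Baire's theorem.

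	Let $t \in G$. If $\Phi^n_t(S)$ is rigid, then for $e,e' \in S$ and $t'$ close to $t$, the relation $e \sim_{t'} e'$ is equivalent to $\Phi^n_t(e) = \Phi^n_t(e')$. This gives~(2), and shows that there are at most $r$ classes. There are at least $r$ classes because, $\Lambda$ being dense, $\E_t$ contains a translate of every rigid stack. Finally the map $C_t \to C_{\beta t}$ is injective by definition, so it is bijective.
\end{proof}

\subsection{Main criterion}

The following result makes no assumption on $g$ or on $K$.

\begin{thm} \label{thm_p}
	Let $p$ be a prime that divides the coincidence rank $r$. Then:
	\begin{enumerate}
		\item if $\nu_p(\chi) \leq 1$, we have $K \geq 2d$,
		\item if $\nu_p(\chi) \geq 2$, we have $\nu_p(g) \geq 2$.
	\end{enumerate}
\end{thm}

It is proved in the next two sections.

\begin{proof}[Proof of theorem~\ref{thm_main}]
	The hypothesis on $g$ gives $\nu_p(g) \leq 1$ for every $p$. By theorem~\ref{thm_p}, a prime $p$ dividing $r$ would satisfy $\nu_p(\chi) \leq 1$, that is, it would divide $c_2, \dots, c_d$. We would also have $K \geq 2d$. So under either assumption we have $r=1$. By lemma~\ref{l_G}, two tiles of $\E$ whose interiors meet are then equivalent at some point $t$. We conclude with theorems~\ref{thm_ov} and~\ref{thm_cs}.
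\end{proof}

\section{Coincidence classes give a reflexive module} \label{s_mod}

\subsection{Sections and chains}

Let $\bR = \Z[\Lambda]$ be the group ring, with basis $(z^x)_{x \in \Lambda}$. We also denote by $\sigma$ its endomorphism $z^x \mapsto z^{\beta x}$. An additive self-map $\sigma$ of an $\bR$-module is \defi{semilinear} if $\sigma(hf) = \sigma(h)\sigma(f)$ for all $h \in \bR$.

A \defi{section} is a function $f(t,c)$ of $t \in G$ and $c \in C_t$, with values in $\Z$ or in $\Fp$. We write $f(t,e)$ for its value on the class of $e \in \E_t$. The formulas
\[
	(z^x f)(t+x, e+x) = f(t,e), \qquad (\sigma f)(\beta t, \Phi^1_t(e)) = f(t,e)
\]
make the sections an $\bR$-module with a semilinear bijection $\sigma$. The constant section $\one$ is fixed by $\sigma$ and by every $z^x$. The \defi{trace} of a section is the function
\[
	\tr f (t) = \sum_{c \in C_t} f(t,c).
\]
The trace commutes with $z^x$ and $\sigma$, which act on functions of $t$ by translation and dilation. We denote by $\theta$ the indicator function of $t>0$.

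The module of \defi{chains} is the free abelian group $\bC$ on $\E$. It is a free $\bR$-module of rank $K$, on which the inflation acts semilinearly. This is essentially the map $E_1(s)$ of~\cite{AI}. A tile $e$ defines a section $[e]$, equal to $1$ at $(t,c)$ if $e \in c$, and to $0$ otherwise. The resulting map from chains to sections is $\bR$-linear and commutes with $\sigma$. We denote its image by $\bF$.

The trace of $[e]$ is the indicator function of $e$. By~\eqref{e_conn}, any endpoint $x$ of a tile of $\E$, and in particular any $x \in \Lambda$, is joined to $0$ by a path of tiles. Summing these tiles with signs, we see that
\begin{equation} \label{e_path}
	\text{some element of $\bF$ has trace } \theta(t) - \theta(t-x).
\end{equation}

\begin{lemme} \label{l_u}
	There exist an integer-valued section $u$ and a subgroup $\Lambda_0$ of finite index in $\Lambda$ such that
	\begin{itemize}
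		\item $u = 0$ near $-\infty$, $u = \one$ near $+\infty$, and $\tr u = r\theta$,
		\item $(1-z^v)u \in \bF$ for every $v \in \Lambda_0$.
	\end{itemize}
\end{lemme}

\begin{proof}
	Let $Q$ be a rigid stack of cardinality $r$. For $t \in G \cap I(Q)$, its tiles represent each class of $C_t$ once. So we can define a section $u_Q$ by
	\[
		u_Q = \sum_{e \in Q} [e] \ \text{ for } t < \sup I(Q), \qquad u_Q = \one \ \text{ for } t > \inf I(Q).
	\]
	If $Q' = \Phi_t^n(Q)$, then $\sigma^n u_Q - u_{Q'}$ is the sum, over $e \in Q$, of the sections of the tiles of $\sigma^n(e)$ that precede $\Phi^n_t(e)$. Thus
	\begin{equation} \label{e_uQ}
		\sigma^n u_Q \equiv u_{Q'} \pmod{\bF}.
	\end{equation}

	There are finitely many narrow stacks modulo $\Lambda$. So we can choose $Q$ narrow, and such that every descendant of $Q$ has a translate of $Q$ among its own descendants. The intervals of the descendants of order $n$ have bounded length and cover the generic points of $\beta^n I(Q)$. For large $n$, two of these descendants are therefore distinct translates of each other. Descending further, we get an integer $m \geq 1$ and two descendants $Q+y$ and $Q+y'$ of order $m$, with $y \neq y'$ in $\Lambda$.

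	The set $\Lambda_0 = \{ v \in \Lambda \mid z^v u_Q \equiv u_Q \bmod \bF \}$ is a subgroup. By~\eqref{e_uQ} we have $\sigma^m u_Q \equiv z^y u_Q \equiv z^{y'} u_Q$. Hence $\Lambda_0$ contains $y-y'$ and is stable under multiplication by $\beta^m$. As $\beta^m$ has degree $d$, this subgroup has finite index.

	The trace of $u_Q$ is the sum of the functions $\theta(t-x)$ over the $r$ tiles $(a,x)$ of $Q$. By~\eqref{e_path}, we obtain $u$ by adding an element of $\bF$ to $u_Q$.
\end{proof}

\subsection{Reduction modulo a prime}

From now on, $p$ is a prime dividing $r$. Let $R = \Fp[\Lambda]$, and let $\m$ be its maximal ideal generated by the elements $1-z^x$. Let $F$ be the module of $\Fp$-valued sections obtained by reducing the values of the elements of $\bF$. Set
\[
	E = \{ f \in F \mid \tr f \in R\,\theta \}, \qquad \tr f = \delta(f)\,\theta \quad \text{for } f \in E.
\]
The $R$-module $E$ is finitely generated and stable under $\sigma$. The linear form $\delta : E \to R$ commutes with $\sigma$. The elements of $E$ have bounded support, so $\delta(E) \subseteq \m$, and~\eqref{e_path} gives
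\[
	\delta(E) = \m.
\]

Let $\mathcal S^+$ and $\mathcal S^-$ be the modules of $\Fp$-valued sections that vanish near $-\infty$ and near $+\infty$ respectively. A non-zero $h \in R$ is the product of a unit and of $1-h_1$, where all the exponents of $h_1$ are positive. For $f \in \mathcal S^+$, the sum $\sum_{n \geq 0} h_1^n f$ is finite on every half-line $t<t_0$. So $h$ acts bijectively on $\mathcal S^+$, and by symmetry on $\mathcal S^-$. The same holds for functions of $t$ alone.

In particular $E$ is torsion-free. Its inclusions in $\mathcal S^+$ and $\mathcal S^-$ extend to linear maps
\[
	E \otimes_R \Frac R \longrightarrow \mathcal S^\pm, \qquad w \longmapsto w^\pm,
\]
which commute with $\sigma$. On each bounded interval, $w^\pm$ agrees with an element of $F$.

Let $D = \Hom_R(E,R)$. The \defi{reflexive hull} of $E$ is the finitely generated module
\[
	\overline E = \Hom_R(D,R) = \{ w \in E \otimes_R \Frac R \mid f(w) \in R \text{ for all } f \in D \}.
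\]
The ring $R$ is free over $\sigma^n(R)$ with basis $(z^b)$, where $b$ runs over representatives of $\Lambda/\beta^n\Lambda$. So for each $f \in D$ there are unique $f_b \in D$ such that, for all $w$,
\begin{equation} \label{e_dec}
	f(\sigma^n w) = \sum_b z^b \, \sigma^n\big(f_b(w)\big).
\end{equation}
This shows that $\sigma(\overline E) \subseteq \overline E$. Here is the main result of this section.

\begin{prop} \label{p_hull}
	We have $\delta(\overline E) = \m$. Moreover, there exist an $R$-linear map $J : \overline E \to R/\m = \Fp$ and an element $w_* \in \overline E$ such that
	\[
		J \circ \sigma = J, \quad J(E) = 0, \quad J(w_*) = 1, \quad (1-z^v)w_* \in E \ \text{ for all } v \in \Lambda_0.
	\]
\end{prop}

\subsection{Proof of the proposition~\ref{p_hull}}

We will show that $w^+ - w^-$ is constant for every $w \in \overline E$. We need a finiteness lemma, whose argument by valuations goes back to Bergman~\cite{Be}.

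\begin{lemme} \label{l_fin}
	A finitely generated torsion $R$-module $W$ that has an injective semilinear self-map is finite.
\end{lemme}

\begin{proof}
	The annihilator $\mathfrak b$ of $W$ is non-zero, and the injectivity gives $\sigma^{-1}(\mathfrak b) \subseteq \mathfrak b$. Suppose that $R/\mathfrak b$ has positive Krull dimension. Consider the finite set of primes $\mathfrak p \supseteq \mathfrak b$ such that $\dim R/\mathfrak p = \dim R/\mathfrak b$. The map $\sigma$ induces an integral injection $R/\sigma^{-1}(\mathfrak b) \to R/\mathfrak b$. By lying over, each of these primes is the preimage under $\sigma$ of one of them. Hence $\sigma^{-1}$ permutes them, and we can fix one of them and $j \geq 1$ with $\sigma^{j}(\mathfrak p) \subseteq \mathfrak p$.

	Some $z^x$ is transcendental over $\Fp$ in $\Frac(R/\mathfrak p)$. So this field has a discrete valuation $\operatorname{val}$ for which the homomorphism $\xi(x) = \operatorname{val}(z^x)$ is non-zero. We can write $\xi(x) = \operatorname{Tr}_{\Q(\beta)/\Q}(\alpha x)$ with $\alpha \neq 0$. For $x \neq 0$, the Pisot property gives $\xi(\beta^n x) = \alpha x \beta^n + o(1)$, which is non-zero for large $n$.

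	Take $h \neq 0$ in $\mathfrak p$. For large $n$, the monomials of $\sigma^{jn}(h)$ have distinct valuations, so $\sigma^{jn}(h) \notin \mathfrak p$. This is a contradiction. Therefore $R/\mathfrak b$ is finite, and so is $W$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p_hull}]
	Let $W = \{ w^+ - w^- \mid w \in \overline E \}$. It is a quotient of the torsion module $\overline E/E$, and it is a module of sections stable under $\sigma$. By lemma~\ref{l_fin} it is finite, so $\sigma(W) = W$.

	Fix $t_0 \in G$ and $e_0 \in \E_{t_0}$. Near $t_0$, each element of $W$ is a finite combination of sections $[e]$. By lemma~\ref{l_G}(2), there is an open interval $U \subseteq e_0$ around $t_0$ such that $t \mapsto f(t,e_0)$ is constant on $U \cap G$ for every $f \in W$.

	Let $e$ and $e'$ be adjacent tiles. By repetitivity, for large $n$ the patch $\sigma^n(e_0)$ contains translates $e+x$ and $e'+x$ that lie in $\beta^n U$. Necessarily $x \in \Lambda$. Given $f \in W$, write $z^x f = \sigma^n f_0$ with $f_0 \in W$. For $t \in G \cap e$ we get
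	\[
		f(t,e) = (\sigma^n f_0)(t+x, e+x) = f_0\big(\beta^{-n}(t+x), e_0\big) = f_0(t_0,e_0),
	\]
	and we get the same value for $e'$. By~\eqref{e_conn}, the section $f$ is constant. So we can define $J$ by
	\[
		w^+ - w^- = J(w)\,\one.
	\]
	This map is linear, it is invariant under $\sigma$, and it vanishes on $E$.

	For $w \in E$ we have $\tr w = \delta(w)\theta = \delta(w)(\theta - 1)$, because $\m$ annihilates the constants. By uniqueness of division, for $w \in \overline E$ we get $\tr w^+ = \delta(w)\theta$ and $\tr w^- = \delta(w)(\theta-1)$. Subtracting, we find that the class of $\delta(w)$ in $R/\m$ is $rJ(w) = 0$. Thus $\delta(\overline E) = \m$.

	Finally, reduce modulo $p$ the section $u$ of lemma~\ref{l_u}. For $v \in \Lambda_0$, the section $f_v = (1-z^v)u$ is in $F$ and has zero trace, so it is in $E$. The quotient $w_* = f_v/(1-z^v)$ does not depend on $v \neq 0$. It belongs to $\overline E$, since $1-z^v$ and $1-z^{v'}$ are coprime in the factorial ring $R$ when $v$ and $v'$ are independent over $\Q$. We have $w_*^+ = u$ and $w_*^- = u - \one$, so $J(w_*) = 1$.
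\end{proof}

\section{Computation of ranks} \label{s_rank}

In this section we prove theorem~\ref{thm_p} by comparing upper and lower bounds on ranks. The rank of a module over a domain is its dimension after extension to the fraction field. Bounding a rank from below by the size of an ideal such as $\delta(\overline E)$ is the theme of Eisenbud and Evans~\cite{EE}. We prove directly the two bounds that we need. We set $d' = \nu_p(\chi)$.

\subsection{The unit part of a module}

A hat denotes the completion at the maximal ideal $\mathfrak M$ of $\bR$ generated by $p$ and the elements $1-z^x$. Let $\Lambda_p = \Lambda \otimes \Z_p$. Then $z^v \in \widehat{\bR}$ is defined for all $v \in \Lambda_p$. For any basis $(v_i)$ of $\Lambda_p$, the ring $\widehat{\bR}$ is the ring of power series over $\Z_p$ in the $z^{v_i}-1$.

Let $N$ be a finitely generated $\bR$-module with a semilinear map $\sigma$. This map acts on each finite set $N/\mathfrak M^jN$. Therefore the limit
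\[
	\pi = \lim_{n \to \infty} \sigma^{n!}
\]
exists on $\widehat N$, and it is idempotent. It satisfies $\pi(hw) = \pi(h)\pi(w)$ for $h \in \widehat{\bR}$. We call $N' = \pi(\widehat N)$ the \defi{unit part} of $N$. It is a finitely generated module over the ring $\bR' = \pi(\widehat{\bR})$. A linear map that commutes with $\sigma$ also commutes with $\pi$. If it is injective or surjective, then so is the induced map between unit parts.

We have $\Lambda_p = \Lambda' \oplus \Lambda''$, where $\beta$ is invertible on $\Lambda'$ and topologically nilpotent on $\Lambda''$. The rank of $\Lambda'$ is $d'$. We have $\pi(z^v) = z^{v'}$, where $v'$ is the component of $v$ in $\Lambda'$. Choosing bases of $\Lambda'$ and $\Lambda''$, we get
\[
	R' = \Fp[[x_1, \dots, x_{d'}]], \qquad \widehat R = R'[[y_1, \dots, y_{d-d'}]].
\]
Let $\m'$ be the maximal ideal of $R'$, and let $\n = (y_1, \dots, y_{d-d'})$ be the kernel of $\pi$ in $\widehat R$. Since $\beta^n$ tends to $0$ on $\Lambda''$, for each $j$ we have
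\begin{equation} \label{e_contr}
	\sigma^n(\n) \subseteq \m^j \widehat R \quad \text{for all large } n.
\end{equation}

\subsection{Upper bounds}

\begin{prop} \label{p_up}
	We have $\rk_R E \leq K-d+1$. If $d' \geq 1$, we also have $\rk_{R'} E' \leq \nu_p(g)+1$.
\end{prop}

\begin{proof}
	Let $v_1, \dots, v_d$ be a basis of $\Lambda_0$, ordered so that $v_1', \dots, v_{d'}'$ are independent over $\Z_p$. By lemma~\ref{l_u} there are chains $T_i \in \bC$ whose sections are $(1-z^{v_i})u$.

	Let $\ell : \bC \to L$ be the additive map that sends a tile to its length. It factors through the specialization $\bC \to \Z^A$ at $z=1$, and $\ell \circ \sigma = \beta\ell$. The length of a chain is the integral of the trace of its section, so $\ell(T_i) = rv_i$. The specializations of the $T_i$ are thus independent, and hence the $T_i$ are independent over $\bR$. The $d-1$ chains
	\[
		Z_i = (1-z^{v_1})\,T_i - (1-z^{v_i})\,T_1, \qquad 2 \leq i \leq d,
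	\]
	are independent, and their sections are zero. So $\rk_{\bR} \bF \leq K-d+1$.

	On $\bC/\mathfrak M\bC = \Fp^A$, the map $\sigma$ acts as $M$. So $\pi$ has rank $k = d'+\nu_p(g)$ on this space. Lift a basis of its image to $\bC'$, and a basis of its kernel to the kernel of $\pi$. This gives a basis of $\widehat{\bC}$, and applying $\pi$ shows that $\bC'$ is free of rank $k$ over $\bR'$.

	The lengths $\ell(\pi T_i) = rv_i'$, for $i \leq d'$, are independent in $L \otimes \Z_p$. As above, $\pi T_1, \dots, \pi T_{d'}$ are independent, and $\pi Z_2, \dots, \pi Z_{d'}$ are independent elements of the kernel of $\bC' \to \bF'$. So $\rk_{\bR'} \bF' \leq k - d' + 1 = \nu_p(g)+1$.

	The modules $\bF$ and $\bF'$ have no $p$-torsion. Their localizations at the prime ideal $(p)$ are therefore free, so reduction modulo $p$ preserves their ranks. To conclude, note that $E \subseteq F$ and $E' \subseteq F'$, and that $F$ and $F'$ are quotients of $\bF/p\bF$ and $\bF'/p\bF'$.
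\end{proof}

\subsection{A lower bound for the unit part}

Let $V$ be the completion of $\overline E$. By flatness of the completion, the $\widehat R$-modules $V$ and $\widehat D$ are dual to each other. By proposition~\ref{p_hull} we have
\[
	\delta(V) = \delta(\widehat E) = \m\widehat R, \qquad \delta(\pi V) = \delta(E') = \m', \qquad J \circ \pi = J.
\]
Subtracting an element of $E'$ from $\pi w_*$, we obtain an element $u_* \in V$ such that
\begin{equation} \label{e_ustar}
	\pi u_* = u_*, \qquad \delta(u_*) = 0, \qquad J(u_*) = 1,
\end{equation}
and such that $(1-z^{v'})u_* \in E'$ for all $v \in \Lambda_0$.

\begin{prop} \label{p_unit}
	If $d' \geq 2$, then $\rk_{R'} E' \geq 3$.
\end{prop}

\begin{proof}
	Let $P$ be the set of $w \in V$ such that $hw \in E'$ for some non-zero $h \in R'$. It contains $E'$ and $u_*$. For such $w$ and $h$ we have $hw = \pi(hw) = h\,\pi w$, so $P \subseteq \pi V$. Thus $P$ is a finitely generated torsion-free $R'$-module, it has the same rank as $E'$, and $\delta(P) = \m'$.

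	The module $P$ is reflexive. Indeed, an element $w$ of its reflexive hull satisfies $h_1w, h_2w \in P$ for some coprime non-zero $h_1,h_2 \in R'$. These are still coprime in $\widehat R$, and $V$ is reflexive. So $w \in V$, and then $w \in P$.

	Consider the exact sequence
	\[
		0 \longrightarrow H \longrightarrow P \xrightarrow{\ \delta\ } \m' \longrightarrow 0.
	\]
	The kernel $H$ is reflexive and contains $u_* \neq 0$. Suppose that $P$ has rank at most $2$. Then $H$ has rank one, so it is free, because $R'$ is factorial.

	If $d' \geq 3$, then $\operatorname{Ext}^1_{R'}(\m',R') = \operatorname{Ext}^2_{R'}(\Fp,R') = 0$, and the sequence splits. This is impossible, since $\m'$ is not reflexive.

	If $d'=2$, then reflexive $R'$-modules are free, so $P$ is generated by two elements. But by~\eqref{e_ustar}, the pair $(J,\delta)$ maps $P$ onto $\Fp \oplus \m'/\m'^2$, which has dimension $3$. This is again impossible.
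\end{proof}

\subsection{A lower bound from the contracting directions}

\begin{prop} \label{p_contr}
	If $d' \leq 1$, then $\rk_R E \geq d+1$.
\end{prop}

We start with a lemma saying that $\delta$ remains non-unimodular when the contracting variables are set to zero. The map $\sigma$ plays here the role that the Frobenius map has in commutative algebra, for example in~\cite{PS}.

\begin{lemme} \label{l_lift}
	Every $\widehat R$-linear map $\varphi : \widehat D \to \widehat R/\n = R'$ satisfies $\varphi(\delta) \in \m'$.
\end{lemme}

\begin{proof}
	Otherwise we can assume that $\varphi(\delta) = 1$. For an $\widehat R$-module $N$, let $N^{(n)}$ be its extension of scalars along $\sigma^n : \widehat R \to \widehat R$. The ring $\widehat R$ is free over $\sigma^n(\widehat R)$, with a finite basis indexed by $\Lambda_p/\beta^n\Lambda_p$. So this extension of scalars commutes with duality.

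	The linear map $V^{(n)} \to V$, $h \otimes w \mapsto h\,\sigma^n w$, therefore has a transpose $\widehat D \to \widehat D^{(n)}$. This transpose sends $\delta$ to $1 \otimes \delta$, because $\delta$ commutes with $\sigma$. Composing it with $1 \otimes \varphi$, we get a linear map
	\[
		\widehat D \longrightarrow (\widehat R/\n)^{(n)} = \widehat R/\sigma^n(\n)\widehat R, \qquad \delta \longmapsto 1.
	\]
	By~\eqref{e_contr}, for every $j$, the set of linear maps $\widehat D \to \widehat R/\m^j\widehat R$ that send $\delta$ to $1$ is non-empty. These sets are finite, so their inverse limit is non-empty. An element of this limit is a linear form on $\widehat D$, that is, an element $w \in V$, and it satisfies $\delta(w) = 1$. This contradicts $\delta(V) = \m\widehat R$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p_contr}]
	Let $c = d-d'$. The ring $R'$ is a field or a discrete valuation ring. So the $R'$-module $\widehat D/\n\widehat D$ is the direct sum of a free module and a torsion module. By lemma~\ref{l_lift}, the coordinates of $\delta$ in the free summand belong to $\m'$. Hence there exist $f \in \m'\widehat D$, a non-zero $h \in R'$, and $f_1, \dots, f_c \in \widehat D$ such that
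	\begin{equation} \label{e_rel}
		h\,(\delta - f) = \sum_{j=1}^c y_j f_j.
	\end{equation}

	Choose $w_1, \dots, w_c \in V$ with $\delta(w_i) = y_i$. Since $\pi y_i = 0$, we can replace $w_i$ by $w_i - \pi w_i$ and assume that $\pi w_i = 0$. Evaluate~\eqref{e_rel} at $w_i$, and compare the coefficients of $y_j$ in $R'[[y_1, \dots, y_c]]$. We find that the matrix $(f_j(w_i))_{i,j}$ is congruent modulo $\n$ to $h(\mathrm{Id} - B)$, where $B$ has its coefficients in $\m'$. Thus
	\begin{equation} \label{e_det}
		\det (f_j(w_i))_{i,j} \notin \n.
	\end{equation}

	If $d'=1$, choose also $w_0 \in E'$ with $\delta(w_0) = x_1$. If $d'=0$, the element $w_0$ is omitted in what follows. In both cases the family $u_*, w_0, w_1, \dots, w_c$ has $d+1$ elements. We claim that the maps $\widehat D \to \widehat R/\n$ that they define are independent over $R'$.

	Suppose that $w = \lambda u_* + \lambda_0 w_0 + \sum_{i \geq 1} \lambda_i w_i$, with coefficients in $R'$, satisfies $\psi(w) \in \n$ for every $\psi \in \widehat D$. Formula~\eqref{e_dec} holds over $\widehat R$, with $\Lambda_p$ in place of $\Lambda$, and it gives $\psi(\sigma^n w) \in \sigma^n(\n)\widehat R$ for every $\psi$. By~\eqref{e_contr} we get $\pi w = 0$, that is, $\lambda u_* + \lambda_0 w_0 = 0$. Applying $\delta$ gives $\lambda_0 = 0$, and then $\lambda = 0$. The conditions $f_j(w) \in \n$, together with~\eqref{e_det}, now give $\lambda_i = 0$ for all $i$. This proves the claim.

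	Consequently, there are $d+1$ forms in $\widehat D$ whose determinant on this family is non-zero modulo $\n$, and so non-zero. Therefore $\rk_R E = \rk_{\widehat R} V \geq d+1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm_p}]
	If $d' \leq 1$, propositions~\ref{p_up} and~\ref{p_contr} give $d+1 \leq K-d+1$. If $d' \geq 2$, propositions~\ref{p_up} and~\ref{p_unit} give $3 \leq \nu_p(g)+1$.
\end{proof}

\section{Families of substitutions on $2d-1$ and $2d$ letters}

\subsection{Optimality of the number of letters}

\begin{thm} \label{thm_ex}
	For every $d \geq 2$, there is a Pisot number of degree $d$, with minimal polynomial $\chi$, such that:
	\begin{enumerate}
		\item primitive substitutions with characteristic polynomial $X^{d-1}\chi$ exist, and all their subshifts have pure discrete spectrum,
		\item for some primitive substitution with characteristic polynomial $X^d\chi$, neither the subshift nor the tiling flow has pure discrete spectrum.
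	\end{enumerate}
\end{thm}

The example has the symmetry of the Thue--Morse substitution, called bar swap in~\cite{BG}.

\begin{proof}
	Let $s_0$ be an irreducible Pisot substitution on $\{1, \dots, d\}$, for example $i \mapsto 1(i+1)$ for $i<d$ and $d \mapsto 1$. Replacing $s_0$ by a power, we can assume that its matrix $N$ is positive, and that its eigenvalues other than the Perron eigenvalue have modulus less than $1/4$. The characteristic polynomial $\chi$ of $4N$ is then the minimal polynomial of a Pisot number.

	On the alphabet $\{1, \dots, d, \bar 1, \dots, \bar d\}$, define
	\[
		s(i) = \phi(s_0(i)), \qquad s(\bar \imath) = \bar\phi(s_0(i)), \qquad \text{where } \ \phi(b) = b\,b\,\bar b\,\bar b, \quad \bar\phi(b) = \bar b\,\bar b\,b\,b.
	\]
	The incidence matrix $\left(\begin{smallmatrix} 2N & 2N \\ 2N & 2N \end{smallmatrix}\right)$ is positive, and its characteristic polynomial is $X^d\chi$. The letters $b$ and $\bar b$ have the same length.

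	The word $1\,1\,\bar 1$ occurs in $\T$. So $\ell_1$ is a return vector, and it translates a tile labeled by $1$ onto the interval of a tile labeled by $\bar 1$. For every $n$, the words $s^n(1)$ and $s^n(\bar 1)$ are obtained from each other by exchanging barred and unbarred letters. The inflations of these two tiles thus never have a common tile. Theorems~\ref{thm_ov} and~\ref{thm_cs} give~(2).

	Now remove the letter $\bar 1$ from the alphabet, and replace it by $1$ in the images of the other letters. The new matrix is positive, it has size $2d-1$, and it has at most $d$ distinct columns. Forgetting the bars is a surjection onto $\Z^d$ that intertwines it with $4N$. So its characteristic polynomial is $X^{d-1}\chi$, and theorem~\ref{thm_main} gives~(1).
\end{proof}

\subsection{More non-zero eigenvalues}

\begin{rem}
	In case~(2) of theorem~\ref{thm_main}, one cannot allow $g$ to have two non-zero roots. The twisted silver mean substitution of~\cite{BG} has four letters and a quadratic unit as Perron eigenvalue, and its spectrum is not pure discrete.
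\end{rem}

In case~(1), we expect that the hypothesis on $g$ can be removed.

\begin{conj} \label{conj}
	If $K<2d$, then the tiling flow has pure discrete spectrum.
\end{conj}

By theorem~\ref{thm_p}, every prime $p$ dividing the coincidence rank of a counterexample satisfies $\nu_p(\chi) \geq 2$ and $\nu_p(g) \geq 2$. Our argument does not exclude such primes, because relation~\eqref{e_rel} uses that $R'$ has dimension at most one.

\end{document}
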